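\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ds}{(-\Delta)^s}
\newcommand{\eps}{\varepsilon}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}

\title[A Liouville theorem for sign-changing solutions]{A Liouville theorem for sign-changing solutions of supercritical fractional equations and nonexistence in general domains}
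\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $0<s<\frac12$. We prove that every nontrivial bounded solution of $\Ds u=|u|^{p-2}u$ in $\R^N$ has a strict sign once $p$ exceeds a number depending only on $N$ and $s$. No decay, symmetry or stability is assumed. We also prove that, for large $p$, the Dirichlet problem has no nontrivial bounded solution, of any sign, in any proper open set whose complement satisfies a measure density condition. The set may be unbounded, disconnected or rough. Both results hold for a general class of nonlinearities, and both fail for $s\ge\frac12$.
\end{abstract}

\maketitle

\section{Introduction}

Let $N\ge1$, $s\in(0,1)$, and let $\Omega\subset\R^N$ be open, the case $\Omega=\R^N$ being allowed. This paper is concerned with the problem
\begin{equation}\label{eq:main}
\Ds u=f(u)\quad\text{in }\Omega,\qquad u=0\quad\text{in }\R^N\setminus\Omega .
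\end{equation}
By a \emph{solution} we mean a function $u\in L^\infty(\R^N)$ which vanishes outside $\Omega$ and satisfies the equation in the sense of distributions. For $p>2$, we denote by $\cF_p$ the class of locally Lipschitz, nondecreasing functions $f:\R\to\R$ with $f(0)=0$ and
\begin{equation}\label{eq:Fp}
tf(t)\ge pF(t)\quad\text{for all }t\in\R,\qquad\text{where } F(t)=\int_0^tf(\tau)\,d\tau .
\end{equation}
The model case is $f(t)=|t|^{p-2}t$. Sums of higher powers and $|t|^{p-2}t\,e^{|t|}$ also belong to $\cF_p$. Since $F\ge0$, the classes $\cF_p$ decrease as $p$ grows. For $f\in\cF_p$, solutions are of class $C^1$ in $\Omega$, see \cite{Sil,RS-reg}.

If $\Omega$ is bounded, regular and starshaped and $p>\frac{2N}{N-2s}>0$, the model problem has only the trivial solution. This was shown by Fall and Weth \cite{FW} for nonnegative solutions, and by Ros-Oton and Serra \cite{RS} in general, as a consequence of their fractional Pohozaev identity. To go beyond starshaped sets, Djitte, Fall and Weth \cite{DFW} proved, for bounded $C^{1,1}$ sets and every Lipschitz vector field $X$, the identity
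\begin{equation}\label{eq:DFW}
\Gamma(1+s)^2\int_{\partial\Omega}\Big(\frac{u}{d^s}\Big)^2X\cdot\nu\,d\sigma=2\int_\Omega F(u)\Div X\,dx-\mathcal E_X(u,u).
\end{equation}
Here $d=\dist(\cdot,\R^N\setminus\Omega)$, and $\mathcal E_X$ is the derivative of the Gagliardo form along the flow of $X$. They deduced nonexistence for large $p$ whenever there is an outward pointing field with
\[
\Div X\ge c_1,\qquad (X(x)-X(x'))\cdot(x-x')\le c_2|x-x'|^2,\qquad s<\frac{c_1}{c_2}-\frac N2,
\]
see \cite[Corollary 1.7]{DFW}, and they exhibited some non-starshaped sets carrying such a field. This raises the question of how much geometry is really needed. For the Laplacian some restriction is necessary, since annuli carry solutions for all $p$ \cite{KW}, although there are nonexistence domains with nontrivial topology \cite{Pa}.

In unbounded sets, the Pohozaev method usually requires decay at infinity, as in the theorem of Esteban and Lions \cite{EL} for the Laplacian. The fractional Liouville theorems known to us which dispense with decay assume instead that the solution is nonnegative, as in \cite{FW2}, or has finite Morse index, as in the work of D\'avila, Dupaigne and Wei \cite{DDW}.

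We show that for $s<\frac12$ and large $p$ none of these assumptions is needed. We begin with the entire space.

\begin{theorem}\label{thm:entire}
Let $0<s<\frac12$. There exists $p_0=p_0(N,s)$ with the following property. If $f\in\cF_{p_0}$ and $u$ is a bounded solution of $\Ds u=f(u)$ in $\R^N$, then either $u\equiv0$, or $u>0$ in $\R^N$, or $u<0$ in $\R^N$.
\end{theorem}

Positive solutions do exist for supercritical powers, see \cite[Proposition 2.1]{ACGW}. For the Dirichlet problem, the only assumption on $\Omega$ is that, for some $\delta\in(0,1)$,
\begin{equation}\label{eq:thick}
|D_r(x)\setminus\Omega|\ge\delta\,|D_r(x)|\qquad\text{for all }x\in\R^N\setminus\Omega\text{ and }r>0,
\end{equation}
where $D_r(x)$ denotes the open ball in $\R^N$.

\begin{theorem}\label{thm:dirichlet}
Let $0<s<\frac12$ and $\delta\in(0,1)$. There exists $p_1=p_1(N,s,\delta)$ with the following property. If $\Omega\ne\R^N$ is an open set satisfying \eqref{eq:thick} and $f\in\cF_{p_1}$, then $u\equiv0$ is the only solution of \eqref{eq:main}.
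\end{theorem}

Every bounded Lipschitz set satisfies \eqref{eq:thick}. Thus, for $s<\frac12$, the geometric hypotheses in \cite{RS,DFW} can be dropped at the cost of a larger exponent.

\begin{corollary}
Let $0<s<\frac12$, and let $\Omega$ be any bounded open set with Lipschitz boundary. Then, for all sufficiently large $p$, the problem
\[
\Ds u=|u|^{p-2}u\quad\text{in }\Omega,\qquad u=0\quad\text{in }\R^N\setminus\Omega
\]
has no nontrivial bounded solution.
\end{corollary}

\begin{example}
(i) Condition \eqref{eq:thick} holds with $\delta=\frac12$ for all convex sets. Hence a single exponent works for half-spaces, slabs, convex cones and paraboloids.

(ii) Theorem~\ref{thm:dirichlet} also applies to Lipschitz epigraphs, to cylinders with bounded Lipschitz section, and to the complement of a periodic array of closed balls.

(iii) If an entire solution is periodic with respect to a full lattice, then $f(u)$ has mean zero. Hence, for $s<\frac12$ and $p\ge p_0(N,s)$, the equation $\Ds u=|u|^{p-2}u$ has no nontrivial bounded solution on any flat $N$-torus.
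\end{example}

\begin{remark}
The range $s<\frac12$ is optimal. Suppose that $s\ge\frac12$ and $p>2$, or that $s<\frac12$ and $2<p<\frac2{1-2s}$. Then $H^s$ embeds compactly into $L^p$ on the circle and on bounded intervals. Constrained minimization and the usual subcritical bootstrap give a nontrivial odd periodic solution on $\R$ and a positive Dirichlet solution on an interval, both bounded, for $f(t)=|t|^{p-2}t$. As functions of $x_1$, they solve \eqref{eq:main} in $\R^N$ and in a slab, respectively. So both theorems fail for $s\ge\frac12$, and $p_0\ge\frac2{1-2s}$ for $s<\frac12$. Our proof is by compactness and gives no explicit upper bound for $p_0$ or $p_1$.
\end{remark}

Let us describe the argument. We do not look for a vector field adapted to $\Omega$. We use \eqref{eq:DFW} only for fields supported inside $\Omega$, in the form it takes for the Caffarelli--Silvestre extension. By \eqref{eq:Fp}, it says that solutions are almost stationary for the Dirichlet energy when $p$ is large. The proof then has three parts.

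First, almost stationary functions whose fractional Laplacian has a sign are strongly compact. This rests on Marstrand's theorem and on the fact that $N-2s$ is not an integer. The idea of using Marstrand's theorem in this way is taken from the work of Millot, Sire and Wang \cite{MSW} on the fractional Allen--Cahn equation, see also \cite{MPS}. We have no $\eps$-regularity theorem uniform in $f$. In its place we use a stopping time argument and a truncation in the spirit of \cite{BM}.

Second, where the solutions keep their sign, their limit as $p\to\infty$ is either $s$-harmonic or constant. The proof uses Almgren's frequency and dimension reduction, as in the theory of segregated configurations \cite{TT,TZ}. It also uses that hyperplanes have zero capacity, which plays a similar role in \cite{TVZ}.

Third, we rescale at a zero of the solution where a H\"older type quotient is nearly maximal. This kind of normalization is also used in \cite{TVZ}. Choosing the exponent between $s$ and $2s$ makes the contribution of the nodal set negligible, and the limit violates a linear Liouville theorem.

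Section~\ref{sec:prelim} contains the Pohozaev identity for the extension and a linear boundary estimate. The three parts of the proof occupy Sections~\ref{sec:compact}, \ref{sec:rigid} and \ref{sec:proof}.

\section{The interior Pohozaev identity and a boundary estimate}\label{sec:prelim}

From now on $0<s<\frac12$, and we set
\[
a=1-2s,\qquad \gamma=N-2s\in(N-1,N).
\]
We write $z=(x,y)\in\R^N\times[0,\infty)$ and identify $\R^N$ with $\{y=0\}$. For $x\in\R^N$ we let $B_r(x)=\{z: y\ge0,\ |z-x|<r\}$. This half-ball includes its flat part $D_r(x)$, so functions in $C^1_c(B_r(x))$ need not vanish there. The centre is omitted when it is $0$. We put
\[
A(u;x,r)=\frac1{|D_r|}\int_{D_r(x)}|u|\,dx',\qquad T(u;x,r)=r^{2s}\int_{\R^N}\frac{|u(x')|}{(r+|x'-x|)^{N+2s}}\,dx',
\]
and we let $\cL_s$ be the space of functions with finite norm $T(u;0,1)$. A dyadic decomposition gives
\begin{equation}\label{eq:tail}
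T(u;x,r)\le C\sum_{j\ge0}2^{-2sj}A(u;x',2^jr)\qquad\text{if }|x-x'|\le2r .
\end{equation}

The extension $U$ of $u\in\cL_s$ is its convolution with the probability density $c\,y^{2s}(|x|^2+y^2)^{-\frac{N+2s}2}$, see \cite{CS}. It solves
\begin{equation}\label{eq:La}
\Div(y^a\nabla U)=0\qquad\text{in }\{y>0\}.
\end{equation}
Let $dm=c_sy^a\,dz$, with $c_s>0$ chosen so that $\Ds u=-c_s\lim_{y\to0}y^a\partial_yU$. All Lebesgue and Sobolev spaces on half-balls refer to $m$, and
\[
de_U=|\nabla U|^2\,dm
\]
is the energy measure of $U$. We use freely the weighted Poincar\'e and trace inequalities and the compactness of the embeddings of $H^1(B_r)$ into $L^2(B_r)$ and $L^2(D_r)$.

A $C^1$ vector field $Y$ with compact support is called \emph{admissible} if $Y_{N+1}=0$ on $\{y=0\}$. For such a field we define
\[
\cP(U,Y)=\int\Big[\Big(\Div Y+a\frac{Y_{N+1}}y\Big)|\nabla U|^2-2\,(DY\,\nabla U)\cdot\nabla U\Big]dm .
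\]
Suppose that $u$ is bounded and solves $\Ds u=f(u)$ near $\overline{D_r(x)}$, with $f\in\cF_p$. Then $\nabla_xU$ and $y^a\partial_yU$ are continuous on $\overline{B_r(x)}$, see \cite{CaSi}. In particular $U\in H^1(B_r(x))$. For test functions $\zeta$ and admissible fields $Y$ supported in $B_r(x)$ we have
\begin{align}
\int\nabla U\cdot\nabla\zeta\,dm&=\int f(u)\,\zeta\,dx,\label{eq:weak}\\
\cP(U,Y)&=2\int F(u)\Div X\,dx,\qquad X=Y(\cdot,0).\label{eq:poho}
\end{align}
Identity \eqref{eq:poho} is the interior counterpart of \eqref{eq:DFW}. To obtain it, integrate the divergence of $c_sy^a\big(|\nabla U|^2Y-2(Y\cdot\nabla U)\nabla U\big)$ over $\{y>\eps\}$. Since $Y_{N+1}=O(y)$, the boundary term tends to $-2\int f(u)\,X\cdot\nabla u\,dx$ as $\eps\to0$.

Next, let $\chi$ be a smooth nonincreasing cut-off function on $[0,\infty)$ which equals $1$ near $0$. Write $\rho=|z-x|$ and $Y_r=\chi(\rho/r)(z-x)$. For every function $U$ of class $H^1$ near the support of $Y_r$, a direct computation gives
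\begin{equation}\label{eq:mono}
r^{\gamma+1}\frac{d}{dr}\Big(r^{-\gamma}\int\chi\Big(\frac\rho r\Big)de_U\Big)=-\cP(U,Y_r)+2\int\frac\rho r\Big|\chi'\Big(\frac\rho r\Big)\Big|(\partial_\rho U)^2\,dm .
\end{equation}

We also need a mean value inequality. Averaging the Poisson kernel of $D_t$ at the origin over $t\in(\frac12,1)$, we obtain a bounded probability density $\phi$ which is comparable to $|h|^{-N-2s}$ for $|h|\ge1$. If $u\in\cL_s$ and $\Ds u\le L$ in $\Omega$ for a constant $L\ge0$, then mollification and the representation formula in balls yield
\begin{equation}\label{eq:mean}
u(x)\le\int\phi(h)\,u(x+rh)\,dh+CLr^{2s}
\end{equation}
for every Lebesgue point $x\in\Omega$ and every $r<d(x)$.

\begin{lemma}\label{lem:barrier}
There exists $\beta=\beta(N,s,\delta)\in(0,s)$ such that the following holds for every open set $\Omega\neq\R^N$ satisfying \eqref{eq:thick} and every $u\in\cL_s$ vanishing outside $\Omega$.
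\begin{itemize}
\item[(i)] If $u$ is bounded and $\Ds u\in L^\infty(\Omega)$, then $|u|\le Cd^\beta$ for some $C$.
\item[(ii)] If $u\le Cd^\beta$ for some $C$ and $\Ds u\le0$ in $\Omega$, then $u\le0$.
\end{itemize}
\end{lemma}

\begin{proof}
For $\eps\ge0$ let $\psi=(d+\eps)^\beta1_\Omega$. Let $x\in\Omega$ and $r=d(x)/2$. Then $\psi(x+rh)\le(1+|h|)^\beta\psi(x)$ for all $h$. By \eqref{eq:thick}, we have $\psi(x+rh)=0$ on a subset of $\{2\le|h|\le3\}$ of measure at least $\delta|D_1|$. Hence
\[
\int\phi(h)\,\psi(x+rh)\,dh\le q\,\psi(x),\qquad q=\int\phi(h)(1+|h|)^\beta\,dh-c\delta .
\]
We fix $\beta$ so small that $q<1$, and we put $S=\esssup_\Omega u_+/\psi$.

In case (ii) we take $\eps=0$. Then $S<\infty$, and \eqref{eq:mean} gives $S\le qS$. In case (i) we take $\eps>0$, so that again $S<\infty$. Using \eqref{eq:mean} where $d\le1$, we get $S\le\max\{\|u\|_\infty,\,qS+CL\}$ with $L=\|\Ds u\|_{L^\infty(\Omega)}$. This bounds $S$ independently of $\eps$, and the same argument applies to $-u$.
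\end{proof}

\section{Compactness of almost stationary functions}\label{sec:compact}

This section is devoted to the following result and to an energy estimate derived from it.

\begin{proposition}\label{prop:compact}
Let $U_n\rightharpoonup U$ weakly in $H^1(B_1)$. Suppose that there are nonnegative Radon measures $\mu_n,\nu_n$ on $D_1$ with $\nu_n(D_1)\to0$ and
\begin{equation}\label{eq:almost}
\int\nabla U_n\cdot\nabla\zeta\,dm=\int\zeta\,d\mu_n,\qquad|\cP(U_n,Y)|\le\int|DY|\,d\nu_n
\end{equation}
for all $\zeta\in C^1_c(B_1)$ and all admissible $Y$ supported in $B_1$. Then $U_n\to U$ strongly in $H^1(B_r)$ for every $r<1$.
\end{proposition}

For a closed cube $Q\subset\R^N$ with centre $x_Q$ and side $l$, we write
\[
B_Q=B_{4Nl}(x_Q),\qquad B_Q^*=B_{20Nl}(x_Q),\qquad w_U(Q)=l^{-\gamma/2}\,e_U(B_Q^*)^{3/2}.
\]
We first show that $w_U$ decays under subdivision.

\begin{lemma}\label{lem:decay}
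There exist an integer $k>40N$ and $\eta>0$, depending only on $N$ and $s$, with the following property. Let $U\in H^1(B_Q^*)$ satisfy $|\cP(U,Y)|\le\int|DY|\,d\nu$ for all admissible $Y$ supported in $B_Q$, where $\nu$ is a nonnegative measure with $\nu(B_Q)\le\eta\,e_U(B_Q^*)$. Then the $k^N$ congruent subcubes $Q'$ of $Q$ satisfy
\[
\sum_{Q'}w_U(Q')\le\tfrac12\,w_U(Q).
\]
\end{lemma}

\begin{proof}
By scaling we may assume that $l=1$ and $e_U(B_Q^*)=1$. Let $\pi$ be the nearest point projection onto $Q$. For a measure $e$ on $B_Q$ of mass at most $1$ and for $0<r<\frac12$, put
\begin{align*}
\vartheta_e(x,r)&=r^{-\gamma}\int\Big(3-\frac{|z-x|}{r}\Big)_+de(z)=\int_0^3r^{-\gamma}e(B_{tr}(x))\,dt,\\
\Phi_r(e)&=\int_{\{\dist(z,Q)\le r\}}\vartheta_e(\pi z,r)^{1/2}\,de(z).
\end{align*}
If $e_i\to e$ vaguely, then $\vartheta_{e_i}(\cdot,r)\to\vartheta_e(\cdot,r)$ uniformly on $Q$. Hence $\Phi_r$ is upper semicontinuous.

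Let $r=20N/k$. For $z\in B_{Q'}^*$ we have $B_{Q'}^*\subset B_{2r}(\pi z)$, and so $r^{-\gamma}e(B^*_{Q'})\le\vartheta_e(\pi z,r)$. The sets $B_{Q'}^*$ have bounded overlap, and therefore
\begin{equation}\label{eq:Phi}
\sum_{Q'}w_U(Q')\le C_0\,\Phi_{20N/k}(e_U)
\end{equation}
with $C_0$ independent of $k$.

Let $\cK$ be the set of measures $e$ on $B_Q$ of mass at most $1$ such that $r\mapsto r^{-\gamma}e(B_r(x))$ is nondecreasing on $(0,2)$ for every $x\in Q$. This set is vaguely compact. For $e\in\cK$, the density $\lim_{r\to0}r^{-\gamma}e(B_r(x))$ exists and is finite at every $x\in Q$. Marstrand's theorem \cite[Theorem 14.10]{Ma} states that if a Radon measure has a positive and finite $\gamma$-dimensional density on a set of positive measure, then $\gamma$ is an integer. So here the density vanishes $e$-a.e.\ on $Q$, and $\Phi_r(e)$ decreases to $0$ as $r\downarrow0$. By Dini's theorem for upper semicontinuous functions, this convergence is uniform on $\cK$. We fix $k$ such that $C_0\Phi_{20N/k}\le\frac14$ on $\cK$.

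If no $\eta$ had the required property, then \eqref{eq:Phi} would give $U_i$ and $\nu_i$ as in the statement with $\nu_i(B_Q)\to0$ and $C_0\Phi_{20N/k}(e_{U_i})>\frac12$. A subsequence of $e_{U_i}$ converges vaguely on $B_Q$ to some $e$. We integrate \eqref{eq:mono} in $r$, let $i\to\infty$, and then let $\chi$ increase to $1_{[0,1)}$. This shows that $e\in\cK$, which contradicts the upper semicontinuity of $\Phi_{20N/k}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:compact}]
We write $e_n=e_{U_n}$ and $w_n=w_{U_n}$. Each $U_n$ solves \eqref{eq:La}, so $U_n\to U$ in $C^1_{loc}(B_1\cap\{y>0\})$. Fix a cube $Q_0$ of side $l_0$ with $B_{Q_0}^*\Subset B_1$, and a function $\zeta=\zeta(x)$ of class $C^1$ with $0\le\zeta\le1$, supported in the interior of $Q_0$. Put $l_j=k^{-j}l_0$ and $G_J=Q_0\times(0,l_J)$. It suffices to prove that
\begin{equation}\label{eq:goal}
\lim_{J\to\infty}\limsup_{n\to\infty}\int_{G_J}\zeta\,de_n=0 .
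\end{equation}

We subdivide $Q_0$ repeatedly into $k^N$ congruent cubes. For given $n$, a cube $Q$ is called \emph{bad} if $\nu_n(B_Q)>\eta\,e_n(B_Q^*)$. Let $E_n$ be the union of the sets $B_Q$ over all bad cubes. By Vitali's covering lemma,
\begin{equation}\label{eq:bad}
e_n(E_n)\le\eta^{-1}\nu_n(D_1)\to0 .
\end{equation}
Let $\cG_j$ be the family of cubes of side $l_j$ which are not bad and have no bad ancestor. Lemma~\ref{lem:decay} gives
\begin{equation}\label{eq:geom}
\sum_{Q\in\cG_j}w_n(Q)\le C2^{-j}.
\end{equation}

Set $W_n(x,y)=U_n(x,y)-U_n(x,l_J)$ on $G_J$. Let $(x,y)\in G_J\setminus E_n$ with $l_{j+1}\le y<l_j$, and let $Q_0\supset Q_1\supset\dots\supset Q_j$ be the cubes containing $x$, which are unique for a.e.\ $x$. Since $(x,y)\in B_{Q_i}$ for all $i\le j$, none of these cubes is bad, so $Q_i\in\cG_i$. The interior gradient estimate for \eqref{eq:La} yields
\[
|\nabla U_n(x,y')|^2\le Cl_i^{-\gamma-2}e_n(B_{Q_i})\qquad\text{for }l_{i+1}\le y'\le l_i .
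\]
Integrating in $y'$, we find $|W_n(x,y)|\le C\sum_{i=J}^j\big(l_i^{-\gamma}e_n(B_{Q_i})\big)^{1/2}$. Together with \eqref{eq:geom}, this implies
\begin{equation}\label{eq:W}
\int_{G_J\setminus E_n}|W_n|\,de_n\le C\sum_{i\ge J}\sum_{Q\in\cG_i}w_n(Q)\le C2^{-J}.
\end{equation}

It remains to estimate the energy on the set where $W_n$ is small. Since $\mu_n\ge0$, the first condition in \eqref{eq:almost} shows that the measures $\mu_n$ are locally uniformly bounded. By approximation, it follows that
\[
\Big|\int\nabla U_n\cdot\nabla\varphi\,dm\Big|\le C\|\varphi\|_\infty
\]
for all bounded $\varphi\in H^1(B_1)$ supported in $B_{Q_0}$. For $\tau>0$ we choose $\varphi=\zeta\max\{-\tau,\min\{W_n,\tau\}\}$ on $G_J$, and $\varphi=0$ elsewhere. This gives
\[
\int_{G_J\cap\{|W_n|<\tau\}}\zeta\,de_n\le C\tau+C\Big(\int_{G_J}|\nabla U_n(x,l_J)|^2\,dm\Big)^{1/2}\le C\tau+C\,e_n(I_J)^{1/2},
\]
where $I_J=B_{Q_0}\cap\{l_J/2<y<2l_J\}$. In the last step we used the interior gradient estimate again. Combining this with \eqref{eq:bad} and \eqref{eq:W}, we obtain
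\[
\limsup_{n\to\infty}\int_{G_J}\zeta\,de_n\le C\tau+C\,e_U(I_J)^{1/2}+C\tau^{-1}2^{-J}.
\]
Letting first $J\to\infty$ and then $\tau\to0$ proves \eqref{eq:goal}.
\end{proof}

The class $\cF_p$ is invariant under $f\mapsto c_1f(c_2\,\cdot)$ whenever $c_1c_2>0$. So we may dilate a solution, or multiply it by a nonzero constant, without changing $p$.

\begin{corollary}\label{cor:energy}
There exist $p_*$ and $C$, depending only on $N$ and $s$, with the following property. Let $f\in\cF_{p_*}$, and let $u\in L^\infty(\R^N)$ solve $\Ds u=f(u)$ in $D_r(x)$. If $u$ does not change sign in $D_r(x)$, then
\[
\int_{B_{r/2}(x)}\big(|\nabla U|^2+r^{-2}U^2\big)dm+\int_{D_{r/2}(x)}uf(u)\,dx\le Cr^\gamma\,T(u;x,r)^2 .
\]
\end{corollary}

\begin{proof}
We may take $x=0$ and $r=1$. Testing \eqref{eq:weak} with $U$ times a cut-off function gives
\begin{equation}\label{eq:uf}
\int_{D_t}uf(u)\,dx\le C_{t,t'}\|U\|_{H^1(B_{t'})}^2\qquad\text{for }t<t'<1 .
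\end{equation}

We claim that for every $\eps>0$ there is $n$ such that
\begin{equation}\label{eq:eps}
e_U(B_{1/4})\le\eps\,e_U(B_1)+n\|U\|_{L^1(B_1)}^2
\end{equation}
whenever $f\in\cF_n$ and $u$ is a bounded function which, in a neighbourhood of $\overline{D_1}$, solves the equation and does not change sign. Otherwise there are counterexamples $u_n,f_n$, which we normalize so that $u_n\ge0$ in $D_1$ and $e_{U_n}(B_1)=1$. Then $U_n\to0$ in $L^1(B_1)$, so $U_n\rightharpoonup0$ in $H^1(B_1)$. By \eqref{eq:uf} and \eqref{eq:Fp}, we have $\int_{D_{3/4}}F_n(u_n)\,dx\le C/n$. In view of \eqref{eq:weak} and \eqref{eq:poho}, Proposition~\ref{prop:compact} applies in $B_{3/4}$. It gives $e_{U_n}(B_{1/4})\to0$, whereas $e_{U_n}(B_{1/4})>\eps$. This proves the claim.

Now let $\frac34\le t<t'\le\frac78$ and $h=t'-t$. We cover $B_t\cap\{y<h/8\}$ by half-balls $B_{h/4}(x_i)$ with $x_i\in D_t$ such that the sets $B_h(x_i)$ have bounded overlap. On these we use \eqref{eq:eps} after rescaling, and on the rest of $B_t$ we use interior estimates. The result is
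\[
e_U(B_t)\le C_N\,\eps\,e_U(B_{t'})+C_\eps(t'-t)^{-b}\|U\|^2_{L^1(B_1)}
\]
for some $b=b(N,s)>0$. We choose $\eps=1/(2C_N)$, which fixes $p_*$. The standard iteration lemma \cite[Lemma 6.1]{Gi} then gives $e_U(B_{3/4})\le C\|U\|_{L^1(B_1)}^2$. Since $\|U\|_{L^1(B_1)}\le CT(u;0,1)$, the assertion follows from the Poincar\'e inequality and \eqref{eq:uf}.
\end{proof}

\section{A rigidity result for the limit problem}\label{sec:rigid}

Let $O\subset\R^N$ be open. We denote by $\cS(O)$ the class of positive solutions $V$ of \eqref{eq:La} for which there is a nonnegative Radon measure $\mu_V$ on $O$ with the following property. Whenever $D_r(x)\Subset O$, we have $V\in H^1(B_r(x))$ and
\begin{align}
\int\nabla V\cdot\nabla\zeta\,dm&=-\int\zeta\,d\mu_V,\label{eq:S1}\\
\int\nabla V\cdot\nabla\big(\zeta\min\{V,c\}\big)\,dm&=0,\label{eq:S2}\\
\cP(V,Y)&=0\label{eq:S3}
\end{align}
for all $c>0$, all $\zeta\in C^1_c(B_r(x))$ and all admissible $Y$ supported in $B_r(x)$. Condition \eqref{eq:S2} is a weak way of saying that $\mu_V$ lives on $\{V=0\}$. We write $K_V=\supp\mu_V\subset O$. Our aim is to show that $K_V$ has no boundary in $O$.

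\begin{proposition}\label{prop:rigid}
Let $O$ be connected and $V\in\cS(O)$. Then either $\mu_V=0$, or the trace of $V$ vanishes a.e.\ in $O$.
\end{proposition}

For $D_r(x)\Subset O$, let $\overline V(x,r)$ be the mean of $V$ over $B_r(x)$ with respect to $m$. As $r\to0$, the functions $\overline V(\cdot,r)$ converge to the trace of $V$ in $L^2_{loc}(O)$. Let $S_r(x)$ be the curved part of $\partial B_r(x)$, equipped with the surface measure $d\sigma$ weighted by $c_sy^a$. We set
\[
\Theta(x,r)=r^{-\gamma}e_V(B_r(x)),\qquad H(x,r)=r^{-\gamma-1}\int_{S_r(x)}V^2\,d\sigma,\qquad\cN=\frac{\Theta}{H}.
\]
By \eqref{eq:S2} with $c\to\infty$, and by \eqref{eq:S3} and \eqref{eq:mono}, we have for a.e.\ $r$
\begin{equation}\label{eq:almgren}
r\,\partial_rH=2\Theta=2r^{-\gamma}\int_{S_r(x)}V\partial_\rho V\,d\sigma,\qquad\partial_r\Theta=2r^{-\gamma}\int_{S_r(x)}(\partial_\rho V)^2\,d\sigma .
\end{equation}
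By the Cauchy--Schwarz inequality, the frequency $\cN(x,\cdot)$ is therefore nondecreasing. If it is identically equal to $\kappa$, then $V$ is homogeneous of degree $\kappa$ about $x$.

\begin{lemma}\label{lem:freq}
There exists $\kappa_0=\kappa_0(N,s)>0$ such that $\cN(x,r)\ge\kappa_0$ whenever $V\in\cS(O)$, $x\in K_V$ and $D_r(x)\Subset O$. Moreover, the trace of $V$ vanishes a.e.\ on $K_V$.
\end{lemma}

\begin{proof}
Since $c=\min\{V,c\}+(c-V)_+$, conditions \eqref{eq:S1} and \eqref{eq:S2} give
\begin{equation}\label{eq:mass}
c\int\zeta\,d\mu_V=-\int\nabla V\cdot\nabla\big(\zeta\,(c-V)_+\big)\,dm .
\end{equation}

Let $W$ solve \eqref{eq:La} in $B_1$ with zero weighted Neumann data on $D_1$, and let $e_W(B_1)\le1$. By even reflection, the H\"older estimate of \cite{FKS} and Caccioppoli's inequality, there is $\tau=\tau(N,s)\in(0,\frac12)$ such that $\tau^{-\gamma}e_W(B_\tau)\le\frac18$. We claim that, for some $\eps=\eps(N,s)>0$,
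\begin{equation}\label{eq:improve}
\Theta(x,r)\le\eps^2\,\overline V(x,r)^2\quad\Longrightarrow\quad\Theta(x,\tau r)\le\tfrac14\,\Theta(x,r).
\end{equation}
If not, rescaling produces functions $V_n$ with $e_{V_n}(B_1)=1$, with $\tau^{-\gamma}e_{V_n}(B_\tau)>\frac14$, and with means $c_n=\overline{V_n}(0,1)\to\infty$. The functions $c_n-V_n$ are bounded in $H^1(B_1)$. So \eqref{eq:mass} with $c=c_n$ shows that $\mu_{V_n}\to0$ locally in $D_1$. By Proposition~\ref{prop:compact}, a subsequence of $c_n-V_n$ converges strongly in $H^1(B_\tau)$ to a function $W$ as above. This contradicts the choice of $\tau$ and proves \eqref{eq:improve}.

By the Poincar\'e inequality, $|\overline V(x,\tau r)-\overline V(x,r)|\le C_1\Theta(x,r)^{1/2}$. Put $\eps_1=\min\{\frac\eps2,\frac1{4C_1}\}$ and suppose that
\begin{equation}\label{eq:small}
\Theta(x,r)<\eps_1^2\,\overline V(x,r)^2 .
\end{equation}
Induction based on \eqref{eq:improve} then gives
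\[
\Theta(x,\tau^jr)\le4^{-j}\Theta(x,r),\qquad\overline V(x,\tau^jr)\ge\tfrac12\overline V(x,r)\qquad\text{for all }j\ge0 .
\]
Since \eqref{eq:small} persists at all centres close to $x$, the trace of $V$ is bounded below near $x$ by some $c>0$. If $\zeta$ is supported close to $x$, then $\zeta(c-V)_+$ has zero trace, so the right-hand side of \eqref{eq:mass} vanishes by \eqref{eq:La}. Hence $x\notin K_V$.

Thus \eqref{eq:small} fails for $x\in K_V$, and the trace and Poincar\'e inequalities give $H\le C(\Theta+\overline V^2)\le C\Theta$. This is the first assertion. By \eqref{eq:almgren}, it implies that $H(x,r)=O(r^{2\kappa_0})$ as $r\to0$. Therefore $\overline V(x,r)\to0$ for every $x\in K_V$, and the second assertion follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rigid}]
By Lemma~\ref{lem:freq}, it is enough to exclude the case $\emptyset\ne K_V\ne O$. We call $x\in K_V$ a \emph{touching point} if it lies on the boundary of an open ball contained in $O\setminus K_V$. Touching points are dense in $O\cap\partial K_V$, which is nonempty because $O$ is connected.

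\smallskip
\emph{Step 1: Blow-up.} Let $x$ be a touching point, and put $V_r(z)=H(x,r)^{-1/2}V(x+rz)$. By \eqref{eq:almgren} and the monotonicity of $\cN$, these functions remain bounded in every $H^1(B_R)$ as $r\to0$. By Proposition~\ref{prop:compact}, applied to $-V_r$, they converge along a sequence $r\to0$ to some $W$, strongly in every $H^1(B_R)$.

We have $W\ge0$ and $\int_{S_1}W^2\,d\sigma=1$, so $W>0$ in $\{y>0\}$. Conditions \eqref{eq:S1}--\eqref{eq:S3} pass to the limit, and hence $W\in\cS(\R^N)$. The frequency of $W$ at the origin is constant and at least $\kappa_0$. Moreover, $K_W$ lies in a half-space. Thus
\begin{equation}\label{eq:cone}
W\in\cS(\R^N)\text{ is homogeneous of some degree }\kappa>0,\text{ and }K_W\neq\R^N .
\end{equation}
Every $W$ satisfying \eqref{eq:cone} has $\mu_W\ne0$. Indeed, otherwise the Harnack inequality of \cite{FKS} would apply to its even reflection, which is incompatible with $\kappa>0$.

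\smallskip
\emph{Step 2: Dimension reduction.} Among all $W$ satisfying \eqref{eq:cone}, we choose one for which the space $L\subset\R^N$ of directions of translation invariance has maximal dimension. Since $\emptyset\neq K_W\neq\R^N$, we have $L\ne\R^N$.

We claim that $\partial K_W\subset L$. Otherwise $K_W$ has a touching point $x\notin L$. By homogeneity, the rescalings $W_r$ at $x$ satisfy $(x+rz)\cdot\nabla W_r=r\kappa W_r$. So Step 1 produces a function which satisfies \eqref{eq:cone} and is invariant under $L+\R x$. This contradicts the maximality of $\dim L$.

It follows that $K_W\setminus L$ is a union of components of $\R^N\setminus L$. Testing \eqref{eq:S1} with a cut-off function and using the monotonicity of $\Theta$, we get
\[
\mu_W(D_r(x))\le Cr^\gamma\,\Theta(x,2r)^{1/2}\le Cr^\gamma\,\Theta(x,2)^{1/2}\qquad\text{for }r\le1 .
\]
As $\gamma>N-1$, this implies $\mu_W(L)=0$, and so $K_W\setminus L\neq\emptyset$. Since $K_W\neq\R^N$, the space $L$ must be a hyperplane. After a rotation or reflection, $K_W=\{x_1\le0\}$.

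\smallskip
\emph{Step 3: The half-space solution is not stationary.} Write $(x_1,y)=\varrho(\cos\theta,\sin\theta)$ and $W=\varrho^\kappa g(\theta)$. Then $g$ is a positive finite energy solution of
\[
-\big((\sin\theta)^ag'\big)'=\kappa(\kappa+a)(\sin\theta)^ag\qquad\text{in }(0,\pi).
\]
It satisfies the natural boundary condition at $0$, and $g(\pi)=0$ by Lemma~\ref{lem:freq}. The function $(1+\cos\theta)^s$ is a positive eigenfunction of the same self-adjoint problem, with eigenvalue $s(s+a)$. Hence $\kappa=s$ and, up to a positive factor, $W=(\varrho+x_1)^s$. In particular,
\[
\partial_{x_1}W=\partial_\varrho W=\frac{sW}\varrho,\qquad|\nabla W|^2=\frac{2s^2W^2}{\varrho^2(1+\cos\theta)} .
\]
Let $Y=\chi(\varrho)\,\xi(x_2,\dots,x_N)\,(1,0,\dots,0)$, where $\chi$ is as in \eqref{eq:mono} and $\xi\geq0$ is a nontrivial test function, omitted if $N=1$. Then
\[
\cP(W,Y)=\int\xi\,\chi'\big(|\nabla W|^2\cos\theta-2\,\partial_{x_1}W\,\partial_\varrho W\big)\,dm=\int\xi\,|\chi'|\,|\nabla W|^2\,dm>0 .
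\]
This contradicts \eqref{eq:S3}.
\end{proof}

\section{Proof of the nonexistence results Theorems \ref{thm:entire} and \ref{thm:dirichlet}}\label{sec:proof}

We prove the two theorems together. For $\Omega=\R^N$, condition \eqref{eq:thick} is void and we put $d\equiv\infty$. Fix $\delta\in(0,1)$, let $\beta$ be given by Lemma~\ref{lem:barrier}, and fix $\alpha$ such that
\[
0<\beta<s<\alpha<2s .
\]
By Lemma~\ref{lem:barrier}(i), solutions of \eqref{eq:main} are continuous on $\R^N$ when \eqref{eq:thick} holds. We have to show that, for $p$ large, a solution which has a zero vanishes identically. The following lemma selects the point and the scale at which we rescale.

\begin{lemma}\label{lem:scale}
Let $\Omega$ satisfy \eqref{eq:thick}, let $f\in\cF_p$, and let $u\not\equiv0$ be a solution of \eqref{eq:main} which has a zero. After a translation, a dilation and a multiplication by a positive constant, we have $u(0)=0$, $A(u;0,1)=1$ and
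\begin{equation}\label{eq:norm}
A(u;x,r)\le2r^\alpha\Big(\frac{1+\ell(0)}{r+\ell(x)}\Big)^{\alpha-\beta}\qquad\text{whenever }u(x)=0\text{ and }r>0 .
\end{equation}
Here $\ell=\min\{d,R\}$ for some $R\ge1$.
\end{lemma}

\begin{proof}
For $R\ge1$ put
\[
q_R(x,r)=r^{-\alpha}\big(r+\min\{d(x),R\}\big)^{\alpha-\beta}A(u;x,r),\qquad q_R^*=\sup_{u(x)=0,\ r>0}q_R(x,r).
\]
We check that $q_R^*<\infty$. For $r\ge1$ we use that $u$ is bounded. For $d(x)/4\le r<1$ we use Lemma~\ref{lem:barrier}(i). In the remaining case we have $r<t/2$, where $t=\min\{d(x),4\}/2$. Since $\alpha<2s$, the interior estimate for the fractional Laplacian \cite{Sil,RS-reg} gives
\[
[u]_{C^\alpha(D_{t/2}(x))}\le Ct^{-\alpha}\Big(\sup_{D_t(x)}|u|+T(u;x,t)+t^{2s}\|f(u)\|_\infty\Big)\le C_u\,t^{\beta-\alpha}.
\]
The last inequality is trivial if $t=2$, and it follows from Lemma~\ref{lem:barrier}(i) otherwise. As $u(x)=0$, this bounds $q_R(x,r)$.

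We have $q_R^*\ge q_1^*>0$, while $q_R(x,r)\le2R^{-\beta}\|u\|_\infty$ for $r\ge R$. So, for $R$ large, there are a zero $x_0$ and a radius $r_0<R$ with $q_R(x_0,r_0)\ge q_R^*/2$. The function $u(x_0+r_0\,\cdot)/A(u;x_0,r_0)$ then has the stated properties, with $R/r_0$ in place of $R$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:entire} and \ref{thm:dirichlet}]
We argue by contradiction. Suppose that there are $p_n\to\infty$, $f_n\in\cF_{p_n}$, sets $\Omega_n$ satisfying \eqref{eq:thick}, and corresponding solutions $u_n\not\equiv0$ whose zero sets $Z_n$ are nonempty. We normalize them as in Lemma~\ref{lem:scale}, and we write $d_n$ and $\ell_n$ for the associated functions.

We have $\min\{d_n,1\}\le\ell_n\le d_n$ and $\ell_n(0)\le\ell_n(x)+|x|$. So \eqref{eq:norm} yields, for all $x\in Z_n$, $r>0$ and $R\ge1$,
\begin{align}
A(u_n;x,r)&\le C_R\,(r^\beta+r^\alpha)&&\text{if }|x|\le R,\label{eq:a}\\
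A(u_n;x,r)&\le C_R\,r^\alpha&&\text{if }|x|\le R\text{ and }d_n(x)\ge1/R,\label{eq:b}\\
A(u_n;x,r)&\le C_R\,r^\beta&&\text{if }d_n(0)\le R.\label{eq:c}
\end{align}

\emph{Step 1: Passage to the limit.} Along a subsequence, $\dist(\cdot,Z_n)\to\dist(\cdot,Z)$ locally uniformly for a closed set $Z\ni0$. We may also assume that one of the following two cases occurs.
\begin{itemize}
\item $d_n(0)\to\infty$. In this case we put $\Omega=\R^N$.
\item $d_n\to d=\dist(\cdot,\R^N\setminus\Omega)$ locally uniformly for an open set $\Omega\ne\R^N$. This set satisfies \eqref{eq:thick}, since Lebesgue measure is upper semicontinuous under Hausdorff convergence of compact sets.
\end{itemize}
In both cases $\R^N\setminus\Omega\subset Z$.

By \eqref{eq:a} with $x=0$ and by \eqref{eq:tail}, the sequence $u_n$ is bounded in $\cL_s$. In any ball $D_r(x)\Subset\R^N\setminus Z$, the functions $u_n$ have no zeros for large $n$. Thus Corollary~\ref{cor:energy} gives
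\begin{equation}\label{eq:local}
\|U_n\|_{H^1(B_{r/2}(x))}^2+\int_{D_{r/2}(x)}u_nf_n(u_n)\,dx\le C_{x,r},\qquad\int_{D_{r/2}(x)}F_n(u_n)\,dx\le\frac{C_{x,r}}{p_n}.
\end{equation}
Hence a subsequence of $u_n$ converges in $L^2_{loc}(\R^N\setminus Z)$ to a function $u$, which we extend by zero to $Z$.

For $\eps<1$, the set $D_R\cap\{\dist(\cdot,Z_n)<\eps\}$ is covered by $C_R\eps^{-N}$ balls of radius $2\eps$ centred in $Z_n$. By \eqref{eq:a}, the integral of $|u_n|$ over this set is at most $C_R\eps^\beta$. Therefore $u_n\to u$ in $L^1_{loc}(\R^N)$. Since $\alpha<2s$, the convergence also holds in $\cL_s$. In particular $A(u;0,1)=1$, and the bounds \eqref{eq:a}--\eqref{eq:c} carry over to $u$ at points of $Z$. Changing the sign of all $u_n$ if necessary, we may assume that
\[
M:=\esssup_{\R^N}u\in(0,\infty].
\]

We claim that
\begin{equation}\label{eq:fzero}
f_n(t)\to0\qquad\text{for }0\le t<M .
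\end{equation}
Indeed, let $t<t'<M$. There is a ball $D_{r/2}(x)$ as in \eqref{eq:local} in which the sets $\{u_n>t'\}$ have measure bounded below for large $n$. Hence $F_n(t')\to0$. By monotonicity, $0\le(t'-t)f_n(t)\le F_n(t')$, and \eqref{eq:fzero} follows. We shall combine \eqref{eq:fzero} with the inequality
\begin{equation}\label{eq:split}
f_n(u_n)_+\le f_n(t)+t^{-1}u_nf_n(u_n)\qquad\text{for }t>0 .
\end{equation}

\smallskip
\emph{Step 2: $f_n(u_n)_+\to0$ in $L^1_{loc}(\R^N\setminus Z)$.} If $M=\infty$, this follows from \eqref{eq:local}, \eqref{eq:fzero} and \eqref{eq:split} by taking $t$ large.

Let $M<\infty$, and let $O$ be a component of $\R^N\setminus Z$. On each compact connected subset of $O$, the function $u_n$ has a strict sign for large $n$. So it suffices to consider a subsequence which is eventually positive on every compact subset of $O$. By \eqref{eq:weak}, \eqref{eq:poho}, \eqref{eq:local} and Proposition~\ref{prop:compact}, the extensions $U_n$ converge to the extension $U$ of $u$ strongly in $H^1(B_r(x))$ whenever $D_r(x)\Subset O$.

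We show that $V=M-U$ belongs to $\cS(O)$. We have $u\le M$ in $\R^N$, and $u\not\equiv M$ by \eqref{eq:a}. Thus $V>0$ in $\{y>0\}$. Passing to the limit in \eqref{eq:weak} gives \eqref{eq:S1}, where $\mu_V$ is the vague limit of $f_n(u_n)\,dx$ on $O$. Passing to the limit in \eqref{eq:poho} gives \eqref{eq:S3}. Finally, for $0<\eps<M$ we test \eqref{eq:weak} with
\[
\zeta\min\{(M-\eps-U_n)_+,\,c\}.
\]
The right-hand side is bounded by $Cf_n(M-\eps)$ in absolute value, so it tends to zero by \eqref{eq:fzero}. Letting first $n\to\infty$ and then $\eps\to0$, we obtain \eqref{eq:S2}.

By Proposition~\ref{prop:rigid}, either $\mu_V=0$ or $u=M$ a.e.\ in $O$. But $O$ contains a ball whose boundary meets $Z$ at some point $x$, and $A(u;x,r)\to0$ as $r\to0$ by \eqref{eq:a}. This excludes the second alternative. So $\mu_V=0$, which is the claim.

\smallskip
\emph{Step 3: $f_n(u_n)_+\to0$ in $L^1_{loc}(\Omega)$.} Let $E\subset\Omega$ be compact. For small $r>0$, the set
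\[
E_{n,r}=\{x\in E: r\le\dist(x,Z_n)<2r\}
\]
is covered by at most $C_Er^{-N}$ balls $D_{r/2}(x_i)$ with $x_i\in E_{n,r}$. The function $u_n$ has no zero in $D_r(x_i)$. On the other hand, it has a zero within distance $2r$ of $x_i$. So \eqref{eq:tail} and \eqref{eq:b} give $T(u_n;x_i,r)\le C_Er^\alpha$ for $n\ge n_E$ and $r\le r_E$. By Corollary~\ref{cor:energy},
\[
\int_{E_{n,r}}u_nf_n(u_n)\,dx\le C_E\,r^{-N+\gamma+2\alpha}=C_E\,r^{2(\alpha-s)}.
\]
Since $\alpha>s$, we can sum these bounds over $r=2^{-j}\eps$, $j\ge1$. For fixed $t\in(0,M)$ and small $\eps$, it then follows from \eqref{eq:split} and \eqref{eq:fzero} that
\[
\limsup_{n\to\infty}\int_{E\cap\{\dist(\cdot,Z_n)<\eps\}}f_n(u_n)_+\,dx\le C_E\,t^{-1}\eps^{2(\alpha-s)}.
\]
For large $n$, the rest of $E$ lies in a fixed compact subset of $\R^N\setminus Z$, where Step 2 applies. Letting $\eps\to0$ proves the claim. Since $u_n\to u$ in $\cL_s$, we conclude that
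\begin{equation}\label{eq:sub}
\Ds u\le0\qquad\text{in }\Omega .
\end{equation}

\smallskip
\emph{Step 4: The case $\Omega\ne\R^N$.} Here $d_n(0)$ is bounded. So \eqref{eq:c} gives $A(u;x',r)\le Cr^\beta$ for all $x'\notin\Omega$ and all $r>0$. By \eqref{eq:sub}, \eqref{eq:mean} and \eqref{eq:tail},
\[
u(x)\le C\,T\big(u;x,d(x)/2\big)\le Cd(x)^\beta\qquad\text{for a.e.\ }x\in\Omega .
\]
Lemma~\ref{lem:barrier}(ii) now gives $u\le0$, which contradicts $M>0$.

\smallskip
\emph{Step 5: The case $\Omega=\R^N$.} By \eqref{eq:b}, we have
\begin{equation}\label{eq:final}
A(u;x,r)\le C_x\,r^\alpha\qquad\text{for all }x\in Z\text{ and }r>0 .
\end{equation}
Suppose first that $u$ is negative on a set of positive measure. Then Steps 1--3 apply to $-u_n$ as well, so $\Ds u=0$ in $\R^N$. For $s<\frac12$, every entire $s$-harmonic function in $\cL_s$ is constant \cite{Fa}. This is impossible, because $u$ changes sign.

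Hence $u\ge0$. Let $O$ be a component of $\R^N\setminus Z$ in which $u\not\equiv0$. Then $u_n$ is eventually positive on compact subsets of $O$, and $\Ds u=0$ in $O$ by Step 2. Choose a ball $D\subset O$ whose boundary contains a point $x\in Z$. Shrinking $D$ towards $x$, we may assume that $u\not\equiv0$ outside $D$. We apply the Poisson formula in smaller concentric balls and let these increase to $D$. This gives
\[
u\ge c\,\dist(\cdot,\partial D)^s\qquad\text{in }D
\]
for some $c>0$. Therefore $A(u;x,r)\ge c'r^s$ for small $r$. Since $\alpha>s$, this contradicts \eqref{eq:final}.

Both cases being impossible, the two theorems follow. For Theorem~\ref{thm:entire} we may take $\delta=\frac12$, so that $p_0$ depends only on $N$ and $s$.
\end{proof}

\end{document}
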